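\documentclass[10pt,journal,twocolumn]{IEEEtran}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\dm}{\overline{d}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Pl}{\mathcal{P}}
\newcommand{\Ts}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Proactive Multicast Scheduling: The Approximability of Mean Delay Is Nearly Logarithmic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A network that predicts its demand can align requests for the same data and serve them with one multicast. This paper determines how much of that gain an efficient scheduler can collect when the demand is arbitrary. With $L$ data sources and mean delay as the objective, this is the classical broadcast scheduling problem. Its best known approximation ratio was $\widetilde{O}(\log^{3/2}L)$, and its best known hardness was $\log^{1/2-\eps}L$. We show that the correct exponent is $1$. First, we give a deterministic polynomial-time scheduler with ratio $O(\log L\log\log L)$. Its loss is essentially additive and decreases with the capacity, and a randomized version needs only a prediction window polynomial in $L$. Second, we show that no polynomial-time scheduler has ratio $o(\log L/\log\log L)$ unless the Exponential Time Hypothesis fails. The scheduler rests on a new {\bf weighted rounding} lemma. The converse rests on a hardness result for the discrepancy of eight permutations.
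\end{abstract}

\begin{IEEEkeywords}
Broadcast scheduling, multicast alignment, predictive traffic, approximation algorithms, discrepancy.
\end{IEEEkeywords}

\section{Introduction}
\IEEEPARstart{A}{} wireless network that knows its future demand can serve many requests with one well-timed transmission. Tadrous, Eryilmaz and El Gamal \cite{TEE} call this effect \emph{multicast alignment}. For Poisson requests spread evenly over $L$ data sources, they derive a lower bound on the diversity gain that grows super-linearly with the look-ahead time. Here we ask how much of the alignment gain a polynomial-time scheduler can collect when the predicted demand is arbitrary. Three observations lead to this question.

\noindent $\bullet$ Symmetry hides the scheduling problem. The multicast analysis of \cite{TEE} relies on earliest deadline first, which ignores how many requests a transmission serves. When demand is uneven, the scheduler must decide which sources to send now and which to hold until more requests gather.

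\noindent $\bullet$ Look-ahead is the resource that alignment spends. A request that is held for $T$ slots must be available $T$ slots before the user needs the data. The mean delay of a schedule therefore measures the mean look-ahead that it needs in order to avoid outage.

\noindent $\bullet$ Prediction turns an information barrier into a computational one. Without prediction, every scheduler can be forced to exceed the optimal mean delay by a factor $\Omega(\sqrt L)$ \cite{BCKN}. With prediction, the problem is known as \emph{broadcast scheduling} \cite{KPV}. It is NP-hard \cite{EH}, and its approximability has been studied for over two decades.

We show that the best ratio attainable in polynomial time is $(\log L)^{1\pm o(1)}$, under a standard complexity assumption. The results are arranged as follows.

\noindent $\bullet$ Section \ref{sec:model} describes the model and the fractional schedules used in the analysis.

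\noindent $\bullet$ Section \ref{sec:upper} gives a scheduler whose mean delay is at most $1+\eps$ times the optimum, plus $\lceil O(\log L\log\log L)/(\eps C)\rceil$ slots, where $C$ is the capacity.

\noindent $\bullet$ Section \ref{sec:window} obtains the same guarantee, in expectation, from a prediction window that is polynomial in $L$ and independent of the horizon.

\noindent $\bullet$ Section \ref{sec:lower} proves that a ratio of order $\log L/\log\log L$ is unavoidable under the Exponential Time Hypothesis (ETH).

\noindent $\bullet$ Section \ref{sec:conc} discusses what remains open.

Earlier approximation ratios for $C=1$ are $O(\sqrt L)$ by Bansal, Charikar, Khanna and Naor \cite{BCKN} and $O(\log^2L/\log\log L)$ by Bansal, Coppersmith and Sviridenko \cite{BCS}. The closest work is that of Bansal, Charikar, Krishnaswamy and Li \cite{BCKL}, who linked the problem to the discrepancy of permutations. They obtained the ratio $\widetilde O(\log^{3/2}L)$ and hardness $\Omega(\log^{1/2-\eps}L)$, which to our knowledge are the best previous bounds. Using \cite{NNN}, they also showed that the natural linear program has integrality gap $\Omega(\log L)$. The maximum delay behaves differently and admits an approximation scheme \cite{IS}.

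We take several ideas from this literature. Rounding to an overloaded schedule and then clearing the backlog comes from \cite{BCKN,BCS}, and cutting the transmissions of a source into blocks at cheap places comes from \cite{BCS}. Our passage from permutations to hard schedules follows the approach of \cite{BCKL}. Two ideas are new. In \cite{BCS,BCKL} the blocks are cut once. We repeatedly round all blocks except a set of small \emph{cost}, and then cut the remaining ones into shorter blocks. In the converse, we nest copies of an NP-hard problem so that violations accumulate while the number of permutations stays constant.

\section{System Model}
\label{sec:model}
A time-slotted server holds $L\ge4$ data sources and can multicast $C\ge1$ of them per slot. The demand is a table of non-negative integers $Q^{[l]}(t)$, $1\le l\le L$, $1\le t\le N$. The entry $Q^{[l]}(t)$ counts the requests for source $l$ that are \emph{released} in slot $t$, meaning that they can be served from slot $t$ on. No statistical assumption is made. Except in Section \ref{sec:window}, the whole table is predicted. Logarithms are to base $2$, and the constants in $O(\cdot)$ are absolute.

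\begin{definition}
A \textbf{schedule} names at most $C$ sources for each slot. A request for source $l$ released in slot $t$ is served in the first slot $\tau\ge t$ in which $l$ is sent, and its \textbf{delay} is $\tau-t+1$. The mean delay over all requests is denoted by $\dm$, and its minimum over all schedules by $\dm^*$.
\end{definition}

In the terms of \cite{TEE}, a request with delay $d$ avoids outage exactly when its look-ahead time is at least $d-1$. A scheduler has \emph{ratio} $\rho$ if $\dm\le\rho\,\dm^*$ for every demand.

We will also use schedules made of fractional transmissions of size $1/k$, which may overload the server.

\begin{definition}
A \textbf{$k$-plan} gives each source a finite non-decreasing list of slots, whose entries are called \textbf{points}. Every request must have at least $k$ points of its source at or after its release. A point in slot $\tau$ offers the delay $\tau-t+1$ to a request released in slot $t\le\tau$. Each request pays the average of the delays offered by its first $k$ such points, and the \textbf{cost} of the plan is the total payment. The plan has \textbf{excess} at most $E$ if every interval $I$ of slots contains at most $k(C|I|+E)$ points.
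\end{definition}

Sources that are never requested are discarded, so every list has at least $k$ points.

\section{Achievable Delay}
\label{sec:upper}
Linear programming gives a $k$-plan of nearly optimal cost and excess at most $1$, with $k<2L$ a power of two. A $1$-plan with excess at most $E$ gives a schedule that adds at most $\lceil E/C\rceil$ to each delay. It remains to halve $k$ repeatedly, as in \cite{LSV}, while controlling the cost and the excess.

\subsection{Weighted Rounding}
The following lemma rounds a set of variables that carries almost all of a given weight.

\begin{lemma}
\label{lem:round}
Let $f_1,\dots,f_B$ be integer-valued functions on a finite range $\{0,1,2,\dots\}$ of times. Suppose that $f_b(0)=0$, that $f_b$ changes value at most $\ell$ times, and that $|f_b(t)-f_b(t')|\le1$ for all $t,t'$. Let $x\in[-1,1]^B$, $w_1,\dots,w_B\ge0$ and $0<\delta\le1/2$. One can compute in polynomial time a vector $X\in[-1,1]^B$ such that
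\begin{equation}
\label{eq:left}
\sum_{b:\,|X_b|<1}w_b\le\delta\sum_bw_b
\end{equation}
and
\begin{multline}
\label{eq:err}
\max_t\Bigl|\sum_b(X_b-x_b)f_b(t)\Bigr|\\
=O\Biggl(\sqrt{\ell\,\log\frac B\delta\,\log\frac{\ell\log(2B)}{\delta}}\Biggr).
\end{multline}
\end{lemma}
\begin{proof}
See Appendix \ref{app:round}.
\end{proof}

With equal weights, $\delta=1/(2B)$ and $\ell\le B$, every variable is rounded and the error is $O(\sqrt\ell\log B)$, the known order for $\ell$ permutations \cite{SST}. For larger $\delta$, one factor $\sqrt{\log B}$ shrinks to roughly $\sqrt{\log(1/\delta)}$, however uneven the weights are. The proof rounds the heavy variables first. It then uses the far more numerous light variables without disturbing the few times at which the error has become large.

\subsection{Halving a Plan}
Call a plan \emph{$Z$-regular} if consecutive points of each list are fewer than $Z$ slots apart and no slot contains more than $Z$ points in total.

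\begin{lemma}
\label{lem:half}
Let $Z\ge16$ and $1/Z\le\eta\le1$. Given a $Z$-regular $2$-plan with any number of sources, one can select in polynomial time a subset of its points such that:
\begin{enumerate}
\item among any three consecutive points of a list, at least one is selected;
\item the selected points form a $1$-plan whose cost is at most $1+\eta$ times that of the $2$-plan;
\item if an interval contains $p$ points, at most $p/2+O(\eta^{-1}\log Z\log\log Z)$ of them are selected.
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix \ref{app:half}.
\end{proof}

The idea is as follows. Keeping every other point of a list preserves the cost on average. To balance the load, the list is cut into blocks that choose their parities separately. If the requests at a cut may pay a factor $O(A)$ more, the blocks can have length $\ell\approx\log Z/\log A$. Such cuts are affordable on blocks that carry a fraction $A^{-2}$ of the cost. Lemma \ref{lem:round} then reduces the unrounded fraction to $A^{-4}$, with error of order
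\begin{equation*}
\sqrt{\frac{\log Z}{\log A}\cdot\log Z\cdot\log A}=\log Z.
\end{equation*}
We may now replace $A$ by $A^2$ and repeat. All blocks are rounded after $O(\log\log Z)$ phases.

\subsection{The Scheduler}
\begin{theorem}
\label{th:upper}
There is an absolute constant $K$ and a deterministic polynomial-time scheduler that, for every demand and every $\eps\in[1/L,1]$, achieves
\begin{equation}
\label{eq:main}
\dm\le(1+\eps)\,\dm^*+\left\lceil\frac{K\log L\,\log\log L}{\eps\,C}\right\rceil.
\end{equation}
In particular, since $\dm^*\ge1$, the choice $\eps=1$ gives the ratio $O(\log L\log\log L)$.
\end{theorem}
\begin{proof}
See Appendix \ref{app:upper}.
\end{proof}

The proof compares with the linear program, so its integrality gap lies between the $\Omega(\log L)$ of \cite{BCKL} and $O(\log L\log\log L)$. Also, once $C\ge K\eps^{-1}\log L\log\log L$, the additive term is a single slot for every demand. This holds, for fixed $\eps$ and large $C$, in the regime of \cite{TEE} where $L$ is proportional to $C$. It continues to hold when $L$ is almost exponential in $C$.

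\section{Finite Prediction Window}
\label{sec:window}
A scheduler has \emph{prediction window} $T$ if its decision in slot $t$ depends only on the requests released up to slot $t+T$.

\begin{theorem}
\label{th:window}
There is a randomized polynomial-time scheduler with prediction window $L^{O(1)}$ whose expected mean delay satisfies \eqref{eq:main} for every demand and every horizon $N$.
\end{theorem}
\begin{proof}
See Appendix \ref{app:window}.
\end{proof}

The benchmark $\dm^*$ still knows the entire future. At $C=1$, a polynomial window thus lowers the ratio from $\Omega(\sqrt L)$ to $O(\log L\log\log L)$, with no extra capacity.

\section{Limits of Efficient Scheduling}
\label{sec:lower}
We reduce from positive 1-in-3-SAT, which asks for a truth assignment that makes exactly one variable true in each of $m\ge2$ given triples. This problem is NP-complete \cite{Sch}. Under ETH it cannot be solved in time $2^{o(m)}$, by the sparsification lemma \cite{IPZ} and the standard linear-size reduction from 3-SAT.

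\subsection{Eight Permutations}
For a coloring $\chi:V\to\{-1,1\}$ and a set $F\subseteq V$, write $\chi(F)=\sum_{v\in F}\chi(v)$.

\begin{lemma}
\label{lem:perm}
Given a formula with $m$ triples and an integer $k\ge1$, one can construct in time $m^{O(k)}$ a set $V$ of even size $n$, with $(14m)^{k-1}\le n\le(14m)^k$, and orderings $\pi_1,\dots,\pi_8$ of $V$ with the following properties.
\begin{enumerate}
\item If the formula is satisfiable, some coloring has $\chi(V)=0$ and $|\chi(F)|\le2$ for every prefix $F$ of every $\pi_j$.
\item Otherwise, for every coloring there are prefixes $F_j$ of $\pi_j$, all of even length, such that
\begin{equation}
\label{eq:gap}
\sum_{j=1}^8(-1)^j\chi(F_j)\ge2k.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix \ref{app:perm}.
\end{proof}

Each ordering will need its own time scale in the scheduling instance. Since there are only eight, that instance has size polynomial in $n$.

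\subsection{Hardness of Approximation}
\begin{theorem}
\label{th:lower}
Let $C=1$, and consider polynomial-time schedulers that know the entire demand.
\begin{enumerate}
\item Under ETH, there is a constant $c>0$ such that none has ratio $c\log L/\log\log L$ for all large $L$.
\item For fixed $\eps\in(0,1)$, none has ratio $O(\log^{1-\eps}L)$ unless NP has quasi-polynomial-time algorithms.
\item None has a constant ratio unless $\mathrm{P}=\mathrm{NP}$.
\end{enumerate}
\end{theorem}
\begin{proof}
See Appendix \ref{app:lower}.
\end{proof}

The theorem holds even if the requests are listed one by one. Under ETH, Theorems \ref{th:upper} and \ref{th:lower} determine the best ratio within a factor $O((\log\log L)^2)$.

\section{Conclusion and Discussion}
\label{sec:conc}
For arbitrary predicted demand, the price of computing a multicast schedule efficiently is a factor $(\log L)^{1\pm o(1)}$ in mean delay. The upper bound is unconditional and essentially additive, and it needs only a polynomial prediction window.

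Several questions remain. We have not determined the power of $\log\log L$, either for the ratio or for the integrality gap. The nearly logarithmic hardness uses an assumption stronger than $\mathrm{P}\ne\mathrm{NP}$. Finally, our results concern mean delay under exact predictions. They do not give the outage exponent of \cite{TEE} for uneven random demand, nor do they cover errors in the predicted table.

\appendices
\section{Proof of Lemma \ref{lem:round}}
\label{app:round}
We move $X$ from $x$ in small steps. The checkpoints below are due to Bohus \cite{Boh}, and freezing a constraint when it becomes large follows Lovett and Meka \cite{LM}. Steps are chosen by an exponential potential, in the spirit of \cite{LRR}.

\emph{Classes and parameters.} Number the variables so that $w_1\ge\dots\ge w_B$. Let $P$ be the least power of two with $P\ge8/\delta$. Class $1$ consists of the indices up to $P^2$, and class $s\ge2$ consists of those in $(P^s,P^{s+1}]$. The number $S$ of non-empty classes satisfies $S\log P\le\log(BP)$.

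A \emph{jump} of $f_b$ is a time $t$ with $f_b(t)\ne f_b(t-1)$. Let $\Ts_s$ be the set of jumps of the functions in classes $1,\dots,s$. Then $|\Ts_s|\le\ell P^{s+1}$. Put
\begin{align*}
\nu&=64\ell\log(BP), & \Gamma&=\ln(2S\ell P^2),\\
\lambda&=\sqrt{\Gamma/\nu}\le1, & \theta&=2\sqrt{\nu\Gamma},
\end{align*}
and $\gamma=1/(2B\ell)$. Define the error and the potential by
\begin{align*}
e(t)&=\sum_b(X_b-x_b)f_b(t),\\
\Psi&=\sum_{s=1}^SP^{1-s}\sum_{t\in\Ts_s}\cosh(\lambda e(t)).
\end{align*}
Initially $\Psi\le S\ell P^2=\frac12\exp(\Gamma)$. We will show by induction on the steps that
\begin{equation}
\label{eq:inv}
\Psi\le\tfrac12\exp(2\Gamma)\le\cosh(\lambda\theta).
\end{equation}

\emph{One step.} The classes are processed in the order $1,\dots,S$. While class $s$ is processed, call $b$ \emph{active} if it lies in class $s$ and $|X_b|\le1-\gamma$. Let $a$ be the number of active variables. We move to the next class as soon as $a\le4P^{s-1}$.

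Otherwise, list the at most $\ell a$ jumps of the active functions in time order, with multiplicity. Call the time of every $(4\ell)$-th entry a \emph{checkpoint}. Consider the vectors $u$ supported on the active variables that satisfy
\begin{itemize}
\item[(a)] $\sum_bu_bf_b(t)=0$ at every checkpoint $t$;
\item[(b)] $\sum_bu_bf_b(t)=0$ at every $t\in\Ts_s$ with $|e(t)|\ge\theta$;
\item[(c)] $\sum_bu_bX_b=0$.
\end{itemize}
There are at most $a/4$ conditions of type (a). By \eqref{eq:inv}, there are at most $P^{s-1}<a/4$ of type (b). These vectors therefore form a subspace of dimension $r\ge a/2-1\ge a/4$. Take an orthonormal basis $u^1,\dots,u^r$ of it. Among the $2r$ moves $X\to X\pm\gamma u^i$, make the one that minimizes $\Psi$. The vector $X$ stays in $[-1,1]^B$, and $a$ does not increase.

\emph{Growth of the potential.} Fix $t$, and let $t'$ be the last checkpoint at or before $t$, or $0$ if there is none. Fewer than $4\ell$ jumps of active functions lie in $(t',t]$. Hence the vector $g=(f_b(t)-f_b(t'))_{b\text{ active}}$ has $\|g\|^2\le4\ell$.

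By (a), the move $\pm\gamma u^i$ changes $e(t)$ by $\pm\gamma\langle u^i,g\rangle$, which has absolute value at most $2\gamma\sqrt\ell\le1$. Recall that $\cosh z\le1+z^2$ for $|z|\le1$. On average over the $2r$ moves, $\cosh(\lambda e(t))$ is therefore multiplied by
\begin{align*}
\frac1r\sum_{i=1}^r\cosh\bigl(\lambda\gamma\langle u^i,g\rangle\bigr)
&\le1+\frac{4\ell\lambda^2\gamma^2}{r}\\
&\le\exp\Bigl(\frac{16\ell\lambda^2\gamma^2}{a}\Bigr).
\end{align*}
The chosen move multiplies $\Psi$ by at most this factor.

By (c), every step increases $\|X\|^2$ by exactly $\gamma^2$. Consider the steps of one class during which $a\in(a_0/2,a_0]$. They move at most $a_0$ variables, so their number is at most $a_0/\gamma^2$, and their sum of $\gamma^2/a$ is at most $2$. In class $s$ we have $4P^{s-1}<a\le P^{s+1}$, which is covered by fewer than $2\log P$ such ranges. Over all steps so far,
\begin{equation*}
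\sum\frac{\gamma^2}{a}\le4S\log P\le4\log(BP).
\end{equation*}
Thus $\Psi$ has grown by a factor of at most $\exp(\lambda^2\nu)=\exp(\Gamma)$. This proves \eqref{eq:inv}. The total number of steps is at most $B/\gamma^2$.

\emph{The error.} While class $s$ is processed, $e$ and the active functions are constant from each time of $\Ts_s$ up to just before the next, and they vanish before the first. By (b), a step therefore leaves $e(t)$ unchanged at every $t$ with $|e(t)|\ge\theta$. Elsewhere it changes $e(t)$ by at most $1$. Hence $|e(t)|\le\theta+1$ throughout.

At the end, round to the nearest sign every variable with $|X_b|>1-\gamma$, and also the at most four other variables of class $1$. This adds at most $B\gamma+4\le5$ to the error, and \eqref{eq:err} follows.

\emph{The unrounded weight.} Class $s\ge2$ has at most $4P^{s-1}$ unrounded variables. Class $s-1$ has at least $P^s/2$ variables, each at least as heavy as any of these. The unrounded weight in class $s$ is thus at most $8/P\le\delta$ times the weight of class $s-1$. Summing over $s$ gives \eqref{eq:left}.

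We have described the walk in exact arithmetic. It has polynomially many steps, each of which may be computed to polynomially many bits. The resulting changes in $e$, $\|X\|^2$ and $\log\Psi$ are negligible, and they fit within the slack in the count of ranges above.

\section{Proof of Lemma \ref{lem:half}}
\label{app:half}
Write a list as $\tau_1\le\tau_2\le\cdots$. \emph{Gap} $i$ lies between points $i$ and $i+1$, and has length $g_i=\tau_{i+1}-\tau_i$. Let $c_i$ be the total payment of the requests whose first available point is $i$. The sum of the $c_i$ over all lists is the cost $c$ of the $2$-plan.

We will cut some gaps, dividing each list into \emph{blocks} of at least two consecutive points. Each block $b$ will receive a sign $X_b$. Its point $i$ then has the sign $\sigma_i=(-1)^iX_b$, and is selected if $\sigma_i=1$. Exactly one of the two points at an uncut gap is selected. Since no two adjacent gaps are cut, property 1) holds.

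\emph{The price of a cut.} For $A\ge2$, call gap $i$ \emph{$A$-cheap} if $g_{i+1}+1\le A(g_i+1)$. Consider a request whose first available point is $i$, and let $d_j$ be the delay that point $j$ offers it. If gap $i$ is not cut, the request is served by $i$ or $i+1$. If it is cut and neither point is selected, the request is served by $i+2$. Averaged over the two sign patterns $\sigma$ and $-\sigma$, its delay is thus at most
\begin{equation*}
\tfrac12(d_i+d_{i+1})+\mathbf 1\{\text{gap $i$ is cut}\}\,d_{i+2}.
\end{equation*}
We have $d_{i+1}\ge g_i+1$, so $d_{i+2}\le(1+A)d_{i+1}$ when the gap is $A$-cheap. Hence the average cost of $\sigma$ and $-\sigma$ is at most $c$ plus a penalty of
\begin{equation}
\label{eq:pen}
2(1+A)\,c_i
\end{equation}
for each cut at an $A$-cheap gap $i$.

\emph{Splitting a block.} Let $q=\lfloor\log Z/\log A\rfloor$. Suppose that a block has at least $q+4$ points. One of the gaps that follow its 2nd through $(q+2)$-th points is $A$-cheap. Otherwise $g+1$ would grow by more than $A^{q+1}>Z$ along these gaps, contradicting regularity. Cut at the first such cheap gap and continue with the right-hand part. We call this procedure \emph{$A$-splitting}. It produces blocks with between $2$ and $\log Z/\log A+3$ points.

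\emph{Initial blocks.} Let $\mu=\lceil12/\eta\rceil$. Apply $2$-splitting to every list, and number the cuts along each list. Retain only the cuts in one residue class modulo $\mu$, choosing the class with the least total $c_i$. By \eqref{eq:pen}, their penalty is at most $6c/\mu\le\eta c/2$. The resulting blocks have at most $\ell_1=\mu\lceil\log Z+3\rceil$ points.

Divide time into periods of $\ell_1Z$ slots, and group the blocks by the period of their first point. The points of a group lie in two consecutive periods, so there are at most $M=2\ell_1Z^2$ of them. Since $\eta\ge1/Z$, we have $\log M=O(\log Z)$.

\emph{Rounding one group.} For a block $b$, let
\begin{equation*}
f_b(t)=\sum_{i\in b:\,\tau_i\le t}(-1)^i.
\end{equation*}
Any difference $f_b(t)-f_b(t')$ is an alternating sum over consecutive indices, so Lemma \ref{lem:round} applies with $\ell$ the largest block size. Start with all $X_b=0$, and put
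\begin{equation*}
A_1=\frac{16\log Z}{\eta},\qquad A_{j+1}=A_j^2.
\end{equation*}
Phase $j=1,2,\dots$ has two steps.
\begin{itemize}
\item Apply Lemma \ref{lem:round} to the blocks of the group with $|X_b|<1$, starting from their current values. Use $\delta=A_j^{-2}$, and let $w_b$ be the sum of the $c_i$ over the gaps inside $b$.
\item Apply $A_j$-splitting to each block that is still unrounded. Its pieces inherit its value $X_b$.
\end{itemize}
In the first phase with $A_j^2>M$, use unit weights instead. By \eqref{eq:left}, that phase rounds every remaining block. There are $O(\log\log Z)$ phases.

By \eqref{eq:left} and \eqref{eq:pen}, the cuts made in phase $j$ have total penalty at most $4A_j\cdot A_j^{-2}c$, summed over all groups. Over all phases this is at most $8c/A_1\le\eta c/2$. Together with the initial cuts, the penalty is at most $\eta c$.

Splitting does not change the function $\sum_bX_bf_b(t)$. By \eqref{eq:err}, phase $1$ changes it by
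\begin{equation*}
O\Biggl(\log Z\sqrt{\frac1\eta\log\frac{\log Z}{\eta}}\Biggr)
=O\Bigl(\frac{\log Z\log\log Z}{\eta}\Bigr).
\end{equation*}
Phase $j+1$ takes place only if $A_j^2\le M$. In that phase $\ell=O(\log Z/\log A_j)$ and $\log(B/\delta)=O(\log Z)$. Since $A_j\ge\log Z$, the last logarithm in \eqref{eq:err} is $O(\log A_j)$. So the phase changes the function by $O(\log Z)$. At the end, the signs of the points of the group up to any time $t$ have a sum of absolute value at most
\begin{equation*}
D=O(\eta^{-1}\log Z\log\log Z).
\end{equation*}

\emph{Combining the groups.} Go through the groups in time order. Reverse all the signs of a group, if necessary, so that the running sum of the group totals stays in $[-D,D]$. At any time, at most two groups have started without finishing. The sum of all signs up to any time is therefore at most $3D$ in absolute value. An interval with $p$ points then contains at most $p/2+3D$ selected points, both under $\sigma$ and under $-\sigma$. This is property 3). Taking the cheaper of $\sigma$ and $-\sigma$ gives property 2).

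\section{Proof of Theorem \ref{th:upper}}
\label{app:upper}
Let $W$ be the number of requests. Put $\beta=\eps/(8L)$ and $H=\lceil L/\beta\rceil$, and use the slots $1,\dots,N+H$.

\emph{The linear program.} A fractional schedule consists of amounts $y_l(t)\in[0,1]$ with $\sum_ly_l(t)\le C$. A request for $l$ released in slot $t$ takes amounts $z(\tau)\in[0,y_l(\tau)]$, $\tau\ge t$, of total $1$, and pays $\sum_\tau z(\tau)(\tau-t+1)$. For a given $y$ it is best to take the earliest available amounts, and the resulting total $\cost(y)$ is convex in $y$.

Let $y^\circ$ be an optimal solution of this linear program, with value $\LP$. An optimal schedule need not idle while a request waits, so it finishes by slot $N+L$. Hence $W\le\LP\le W\dm^*$.

Set $y=(1-\beta)y^\circ+\beta/L$. The constant schedule $1/L$ costs at most $LW$, so
\begin{equation}
\label{eq:mix}
\cost(y)\le\LP+\beta LW\le(1+\eps/8)\,\LP.
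\end{equation}
Under $y$, every source receives a total amount of at least $1$ in any $H$ consecutive slots.

\emph{The first plan.} Choose $J$ with $L\le2^J<2L$. For a source $l$ and an offset $\alpha\in(0,2^{-J}]$, place a point in each slot where the cumulative sum of $y_l$ first reaches $\alpha+i2^{-J}$, for $i=0,1,\dots$, counting multiplicity. If $\alpha$ is uniform, every request pays in expectation exactly what it pays under $y$. The cost is piecewise constant in $\alpha$, with at most $N+H+1$ pieces, so we can find the best offset for each source.

This gives a $2^J$-plan $\Pl_J$ of cost at most $\cost(y)$. An interval $I$ contains at most $2^JC|I|+L$ points, so the excess is at most $1$. Every slot contains at most $2L^2$ points.

\emph{Halving.} For $j=J,\dots,1$, we turn the $2^j$-plan $\Pl_j$ into a $2^{j-1}$-plan $\Pl_{j-1}$ by deleting points. We maintain the following property, which holds for $j=J$: any $2^{J-j}H$ consecutive slots contain at least $2^j$ points of each source in $\Pl_j$.

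Let $h=2^{j-1}$. Divide each list into $h$ lists according to the index of a point modulo $h$. Treat these as separate sources, each with a copy of the requests of the original source. Any $2h$ consecutive points include exactly two from each new list. We therefore obtain a $2$-plan of cost $h\cdot\cost(\Pl_j)$, in which each list has two points in any $2^{J-j}H$ consecutive slots. This plan is $Z$-regular for $Z=LH=L^{O(1)}$.

Apply Lemma \ref{lem:half} with $\eta_j=\eps/(8j^2)\ge1/Z$, and merge the selected points of the $h$ lists of each source to form $\Pl_{j-1}$. The three conclusions of the lemma give the following.
\begin{itemize}
\item Each of the $h$ lists keeps a point in any $2^{J-j+1}H$ consecutive slots, so the maintained property holds for $j-1$.
\item The first $h$ merged points available to a request offer no more total delay than the first available points of the $h$ separate lists. Hence $\cost(\Pl_{j-1})\le(1+\eta_j)\cost(\Pl_j)$.
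\item The excess grows by $O(\log L\log\log L)/(\eta_jh)$.
\end{itemize}
Since $\sum_jj^22^{-j}$ converges, $\Pl_0$ has excess at most $E=K\eps^{-1}\log L\log\log L$ for an absolute constant $K$. Since $\sum_j\eta_j\le\eps/4$,
\begin{equation}
\label{eq:prod}
\cost(\Pl_0)\le\exp(\eps/4)\,\cost(\Pl_J)\le(1+\eps)\,\LP.
\end{equation}

\emph{Clearing the backlog.} Regard each point of $\Pl_0$ as a transmission that joins a first-come-first-served queue in its slot. Send up to $C$ transmissions per slot. Consider a point in slot $t$, and let $s\le t$ be the latest slot that begins with nothing left over from earlier slots. Every slot from $s$ on is full until this point is sent. The points sent from $s$ on, up to and including this one, lie in $[s,t]$, so they number at most $C(t-s+1)+E$. The point is therefore sent by slot $t+\lceil E/C\rceil$. Each delay grows by at most $\lceil E/C\rceil$, and \eqref{eq:main} follows from \eqref{eq:prod}.

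\section{Proof of Theorem \ref{th:window}}
\label{app:window}
We modify the scheduler of Appendix \ref{app:upper} and keep its notation.

Divide time into segments of $G=\lceil8H^2/\eps\rceil$ slots, with a uniformly random shift. Call a request \emph{late} if it is released in the last $H$ slots of its segment. In each segment, solve the linear program for the requests of that segment that are not late, with the added constraints $y_l(t)\ge\beta/L$. Concatenate the solutions.

The fractional schedule in \eqref{eq:mix} satisfies these constraints and serves every such request within its segment. So these requests pay in total at most the right side of \eqref{eq:mix}. Any request pays at most $H$, and it is late with probability $H/G$. The expected cost is therefore at most
\begin{equation*}
(1+\eps/8)\LP+WH^2/G\le(1+\eps/4)\,\LP.
\end{equation*}

Three remaining choices use the whole demand. They are the offsets $\alpha$, the residue class modulo $\mu$, and the choice between $\sigma$ and $-\sigma$. Each was justified by averaging. Make them independently and uniformly at random in advance, afresh for every call of Lemma \ref{lem:half}. The excess bound is unchanged. The bound \eqref{eq:prod} holds in expectation, because $\exp(\eps/2)\le1+\eps$.

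All other operations proceed from left to right. The linear programs look $G$ slots ahead. Splitting looks $O(\log Z)$ points ahead in a list. The signs of a group depend only on its points, on requests released no later than those points, and on earlier groups. Each of the $J$ halving stages thus looks $O(\ell_1Z)=L^{O(1)}$ slots beyond its output, and the total window is $L^{O(1)}$.

\section{Proof of Lemma \ref{lem:perm}}
\label{app:perm}
\emph{Tests.} Add a variable $x_0$, and write each triple $\{i,i',i''\}$ as the equation $x_0+x_i+x_{i'}+x_{i''}=0$ over $\{-1,1\}$. Solutions are closed under negation, so we may take $x_0=1$. The equations are then solvable exactly when the formula is satisfiable.

For each of the $4m$ occurrences $o$ of a variable, create two elements $o$ and $\bar o$. Call the resulting set $U$. Let $o^+$ be the next occurrence of the same variable, in cyclic order. Define three partitions of $U$:
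\begin{itemize}
\item $\Pi_1$ consists of the pairs $\{o,\bar o\}$;
\item $\Pi_2$ consists of the pairs $\{\bar o,o^+\}$;
\item $\Pi_3$ has two parts for each equation, namely its four elements $o$ and its four elements $\bar o$.
\end{itemize}
Some coloring of $U$ gives every part the sum zero if and only if the formula is satisfiable.

A \emph{test} of type $a\in\{1,2,3\}$ is a part $F\in\Pi_a$, with value $\chi(F)$. A test of type $4$ is a part $F\in\Pi_1$, with value $-\chi(F)$. There are $14m$ tests, and all values are even.

If the formula is unsatisfiable, every coloring has a test of value at least $2$. Indeed, a part of $\Pi_1$ with nonzero sum gives such a test of type $1$ or $4$. If there is no such part, then $\chi(U)=0$. In that case one of $\Pi_2$ and $\Pi_3$ has a part with nonzero sum, and hence also a part with positive sum.

\emph{Nesting.} We place copies of $U$ on a tree, an arrangement suggested by Hoffman's example in discrepancy theory \cite{Mat}. Take a complete $14m$-ary tree of depth $k$, and label the edges below each internal node by the tests. Give each internal node its own copy of $U$, and let $V$ be the union of the copies. Then $n=8m\sum_{i<k}(14m)^i$, which lies in the stated range.

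An edge \emph{holds} the elements of its test in the copy at its upper end. For each type $a$, every element of $V$ is held by exactly one edge of type $a$.

Traverse the tree in depth-first order. The ordering $\mathrm{in}_a$ lists the elements held by each edge of type $a$ when that edge is descended. The ordering $\mathrm{out}_a$ lists them when it is ascended. Put $\pi_{2a}=\mathrm{in}_a$ and $\pi_{2a-1}=\mathrm{out}_a$ for $a\le3$, and put $\pi_7=\mathrm{in}_4$ and $\pi_8=\mathrm{out}_4$.

If the formula is satisfiable, use a coloring with all sums zero in every copy. Each ordering is then a concatenation of zero-sum sets of size at most four. This proves 1).

Otherwise, fix any coloring of $V$. Walk down from the root, always following a test of value at least $2$. Let $F_j$ be the prefix of $\pi_j$ that has been listed when the traversal visits the leaf so reached. It has even length. The prefix of $\mathrm{in}_a$ consists of the prefix of $\mathrm{out}_a$ together with the elements held by the type-$a$ edges on our path. The left side of \eqref{eq:gap} is therefore the sum of the $k$ test values on the path. This proves 2).

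\section{Proof of Theorem \ref{th:lower}}
\label{app:lower}
\emph{The demand.} Take $V$ and the orderings from Lemma \ref{lem:perm}, and put $\Delta=2kn$. Every element of $V$ is a source. Time consists of nine frames. Frame $j$ has $n/2$ \emph{open} slots followed by $\Delta^j$ \emph{busy} slots.
\begin{itemize}
\item Each busy slot of frame $j$ releases $n\Delta^{9-j}$ requests for a \emph{private} source, which is requested nowhere else.
\item For $j\le8$, the element of rank $r$ in $\pi_j$ receives $\Delta^{9-j}$ requests in open slot $\lceil r/2\rceil$ of frame $j$.
\end{itemize}
The numbers of sources, slots and requests are all $m^{O(k)}$, and $L\ge n$.

\emph{Satisfiable formulas.} Let $\chi$ be the coloring in part 1) of the lemma. In frame $j$, send the $n/2$ elements of color $(-1)^{j+1}$ in the order $\pi_j$, or in any order if $j=9$. Send the $i$-th of them in slot $i+1$ of the frame. For $j\le8$ its rank is at most $2i+2$, so its requests have been released by then. Send each private source one slot after its release. No two transmissions collide.

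Private requests have delay $2$. A request for an element in frame $j$ is served by the elements sent in frame $j$ or $j+1$, so its delay is at most $\Delta^j+n+1\le2\Delta^j$. The total delay is at most
\begin{equation}
\label{eq:yes}
9\cdot2n\Delta^9+8\cdot2n\Delta^9=34\,n\Delta^9.
\end{equation}

\emph{Unsatisfiable formulas.} Suppose that a schedule has total delay $\kappa n\Delta^9$. We show that $\kappa\ge k/480$, and may assume that $\kappa<k$.

During frame $j$, each waiting private source carries at least $n\Delta^{9-j}$ requests. So among the last $\Delta^j/2$ slots of the frame there is a slot $t_j$ at whose end at most $2\kappa$ private sources are waiting. Put $t_0=0$. Two facts follow.
\begin{itemize}
\item[(i)] Any interval ending at $t_j$ contains at most $2\kappa$ more transmissions of elements than it has open slots. This is because all but $2\kappa$ of the private sources released in the interval are sent in it.
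\item[(ii)] The requests for an element in frame $j\le8$ are served by slot $t_{j+1}$. Otherwise they alone would contribute at least $\Delta^{9-j}\Delta^{j+1}/2=kn\Delta^9$ to the total delay.
\end{itemize}

Let $E_j$ be the set of elements sent in $(t_{j-1},t_j]$. For $j\le8$, let $R_j\subseteq E_j$ consist of those sent in this interval at or after their release in frame $j$. By (i), $|E_j|\le n/2+2\kappa$. By (ii), $V\setminus R_j\subseteq E_{j+1}$. Therefore both $R_j$ and $V\setminus R_j$ have at least $n/2-2\kappa$ elements.

For $j\le7$, the sets $V\setminus R_j$ and $R_{j+1}$ are subsets of $E_{j+1}$, and each misses at most $4\kappa$ of its elements. They thus differ in at most $8\kappa$ elements. Define $\chi=1$ on $R_1$ and $\chi=-1$ elsewhere. By induction, each $R_j$ differs from the set of color $(-1)^{j+1}$ in at most $56\kappa$ elements.

Let $F$ be a prefix of $\pi_j$ of length $2i$. The elements of $R_j\setminus F$ are sent after the first $i$ slots of frame $j$ and no later than $t_j$. By (i), there are at most $n/2-i+2\kappa$ of them. Hence $|R_j\cap F|\ge i-4\kappa$, and $F$ contains at least $i-60\kappa$ elements of color $(-1)^{j+1}$. This gives
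\begin{equation*}
(-1)^j\chi(F)\le120\kappa.
\end{equation*}
Summing over the eight prefixes in \eqref{eq:gap} yields $2k\le960\kappa$, as claimed.

\emph{Choice of $k$.} By \eqref{eq:yes}, a polynomial-time scheduler whose ratio on this instance is below $k/16320$ decides the formula in time $m^{O(k)}$. Also, $\log L=\Theta(k\log m)$.

For part 1), take $k=\lceil\sqrt m\rceil$. Then $\log L/\log\log L=O(k)$. For a small enough $c$, the formula would be decided in time $2^{O(\sqrt m\log m)}$, contradicting ETH.

For part 2), take $k=\lceil(\log m)^{1/\eps}\rceil$. Then $\log^{1-\eps}L=O(k^{1-\eps^2})=o(k)$, and the running time is quasi-polynomial.

For part 3), take $k$ to be a sufficiently large constant.

\end{document}
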